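\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts,mathpazo}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}

\title[Coloring circular arcs]{Coloring circular arcs within six fifths of the optimum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $\varepsilon>0$, we give a deterministic polynomial-time
algorithm that colors every circular-arc graph $G$ with at most
$(6/5+\varepsilon)\chi(G)$ colors. This improves the ratio $3/2$ that
follows from Karapetian's theorem of 1980, and also the ratio
$1+1/e+o(1)$ obtained by Kumar when the chromatic number is large compared
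with the logarithm of the order. The same guarantee holds for routing and
wavelength assignment on an undirected ring, where the algorithm chooses
the routes as well as the colors. We also construct circular-arc graphs
with $\chi\ge(10/9-o(1))\chi_f$ and $\chi_f\to\infty$, so the chromatic
and fractional chromatic numbers of these graphs need not agree
asymptotically.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}
How close to the optimum can one get, in polynomial time, when coloring
arcs of a circle so that intersecting arcs have different colors?
We study this question together with its routing version. Let $C$ be a
cycle. A \emph{request} consists of two distinct vertices of $C$, its
\emph{ends}, and one or both of the paths joining them, its
\emph{allowed routes}. A \emph{solution} gives each request an allowed
route and a color, in such a way that routes of one color are
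edge-disjoint. The \emph{optimum} is the least number of colors in a
solution. Throughout, a path is identified with its edge set. The
\emph{load} of a family of paths on an edge is the number of its members
containing that edge.

With one allowed route per request this is circular-arc coloring.
Garey, Johnson, Miller, and Papadimitriou~\cite{GJMP} showed that it is
NP-hard, although for each fixed $k$ a $k$-coloring can be found in
polynomial time whenever one exists. Tucker~\cite{Tucker} conjectured
that $\chi\le3\omega/2$ for circular-arc graphs. Karapetian~\cite{Kar}
proved this, and his proof gives a $3/2$-approximation. By randomized
rounding, Kumar~\cite{Kumar01} reached $1+1/e+o(1)$ for families of $n$
arcs whose chromatic number is large compared with $\log n$. When both
routes are allowed, Raghavan and Upfal~\cite{RU} obtained the ratio $2$,
Cheng~\cite{Cheng} improved it by a term that tends to zero with the size
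of the ring, and Kumar~\cite{Kumar98} obtained $3/2+1/(2e)+o(1)$ under a
similar logarithmic hypothesis. To our knowledge, these results leave
open whether a constant ratio below $3/2$ for the first problem, or below
$2$ for the second, is possible on all inputs. We improve both to the
same value.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a deterministic polynomial-time
algorithm that, given requests on a cycle with optimum $k$, finds a
solution with at most $(6/5+\varepsilon)k$ colors.
\end{theorem}

\begin{coro}\label{cor:arcs}
For every $\varepsilon>0$, every circular-arc graph $G$ can be colored
with at most $(6/5+\varepsilon)\chi(G)$ colors in deterministic
polynomial time.
\end{coro}
\begin{proof}
Compute an arc model with distinct endpoints~\cite{McC}, and let $C$ be
the cycle through these endpoints. Two arcs intersect exactly when the
corresponding paths share an edge. Make each path the only allowed route
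of a request and apply Theorem~\ref{thm:main}.
\end{proof}

The degree of the polynomial grows very quickly with $1/\varepsilon$,
and we do not claim that $6/5$ is the best possible ratio.

It is natural to ask whether the fractional chromatic number $\chi_f$
would lead to a ratio close to one. Niessen and Kind~\cite{NK} proved
that $\chi=\lceil\chi_f\rceil$ when no arc contains another. For general
arcs, no bound of the form $\chi\le\lceil\chi_f\rceil+1$, or even
$\chi\le(1+o(1))\chi_f$, can hold.

\begin{prop}\label{prop:gap}
For every positive integer $m$ there is a circular-arc graph on $6m$
vertices with $\chi\ge5m/2$ and $2m\le\chi_f\le(9m+3)/4$.
\end{prop}
\begin{proof}
On a circle of length $15m$ take the arcs
\[
 A(j,i,s)=[\,5mj+4i+1-s,\ 5m(j+1)+4i-1+s\,]
\]
for $j\in\mathbb Z_3$, $1\le i\le m$ and $s\in\{0,1\}$. The $2m$ arcs
with a given $j$ have a common point, so $\chi_f\ge2m$. The arcs
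$A(j,i,s)$ and $A(j+1,i',s')$ intersect exactly when $i>i'$, or when
$i=i'$ and $s=s'=1$. Hence an independent set has at most three arcs. If
it has three, they share one value of $i$, and at least two of them have
$s=0$. For each $i$ only three arcs have $s=0$, so a coloring has at most
$m$ classes of size three. This gives $6m\le2\chi+m$.

For a fractional coloring, give weight $1/2$ to each of the $3m$ triples
$\{A(j,i,1),A(j+1,i,0),A(j+2,i,0)\}$. Give weight $1/4$ to each pair
$\{A(j,i,1),A(j+1,i+1,1)\}$ with $i<m$, and to each of the six singletons
$\{A(j,1,1)\}$ and $\{A(j,m,1)\}$, counted with multiplicity. Every arc
is covered with weight one, and the total weight is $(9m+3)/4$.
\end{proof}

Our algorithm fixes a set $P$ of boundedly many edges. Routes avoiding a
common edge form an interval family, so the solutions in which each color
misses an edge of $P$ are described, up to a small error, by a linear
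program. A color class that covers $P$ with $j\ge2$ routes can be traded
for the $j$ sets obtained by omitting one of these routes, each with
weight $1/(j-1)$. This costs little when $j$ is large, in line with the
bounds of Tucker~\cite{Tucker} and Valencia-Pabon~\cite{VP} for families
in which many arcs are needed to cover the circle. For $j=2$ it doubles
the cost. We therefore choose the classes with small $j$ explicitly, by
local search, and leave the other requests to the linear program.

Judging a packing by the cost of completing it is the idea of the
semi-local optimization of Duh and F\"urer~\cite{DF}. Here that cost
depends only on boundedly many counts, which come from a variant of
linear grouping~\cite{FL}. After smoothing, the cost behaves like a
linear function under bounded exchanges, and its coefficients are dual
prices. Local search for set packing was analyzed by Hurkens and
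Schrijver~\cite{HS} and, with weights, by Arkin and Hassin~\cite{AH}.
Lemma~\ref{lem:exchange} is a new estimate of this kind for the weights
that arise from such prices. It is the source of the constant $1/5$.

\section{Local exchanges in priced packings}\label{sec:exchange}
For a real function $\nu$ and a finite set $X$, write
$\nu(X)=\sum_{x\in X}\nu(x)$. Let $V$ be a finite set, let
$y\colon V\to[0,1]$, and let $K\ge2$ be an integer. A nonempty set
$e\subseteq V$ is \emph{admissible} if $|e|\le K$ and
$y(e\setminus\{v\})\le1$ for every $v\in e$. Its \emph{gain} is
$u(e)=y(e)-1$. Thus
\begin{equation}\label{eq:gain}
 u(e)\le y(v)\le1\qquad(v\in e).
\end{equation}
A \emph{packing} is a family of pairwise disjoint sets, and the gain
$u(M)$ of a packing $M$ is the sum of the gains of its members.

\begin{lemma}\label{lem:exchange}
Let $0<\eta\le1$, and put $r=\lceil\eta^{-2}\rceil$ and $t=K^{2r+1}$.
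Let $M$ and $O$ be packings of admissible sets. Suppose that
$u(S)\le u(F)+\eta$ whenever $F\subseteq M$ and $S\subseteq O$ have at
most $t$ members each and no member of $M\setminus F$ meets a member of
$S$. Then
\[
 u(O)\le u(M)+\tfrac15|O|+\eta\,(2|O|+|M|).
\]
\end{lemma}

\begin{proof}
For $o\in O$ let $N(o)$ be the set of members of $M$ that meet $o$, and
let $N(S)=\bigcup_{o\in S}N(o)$. We move money from $M$ to $O$ in rounds.
At time $s$, a set $e\in M$ holds $p_s(e)$ and a set $o\in O$ holds
$d_s(o)$. Initially $p_0(e)=u(e)+\eta$ and $d_0(o)=0$. Put
\[
 g_s(o)=\sum_{e\in N(o)}p_s(e)-\max_{e\in N(o)}p_s(e),
\]
with $g_s(o)=0$ if $N(o)$ is empty. Call $o$ \emph{needy} at time $s$ if
$u(o)>d_s(o)+g_s(o)+\eta$. If $N(o)$ is empty, the hypothesis gives
$u(o)\le\eta$, and $o$ is never needy. In round $s+1$, each set $o$ that
is needy at time $s$ takes $\eta$ from one $e\in N(o)$ for which $p_s(e)$
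is largest.

We claim that $p_s\ge0$ for $0\le s\le r$. For $s=0$, apply the
hypothesis with $F=\{e\}$ and $S=\emptyset$. Now let $s\ge1$, and suppose
that the claim holds at all earlier times. For a pair $(F,S)$ with
$N(S)\subseteq F$ define
\[
 \Psi_i(F,S)=p_i(F)+d_i(S)-u(S).
\]
Let $1\le i\le s$, and let $S^+$ consist of the members of $O\setminus S$
that took money from $F$ in round $i$. Everything received by $S$ comes
from $F$, so $\Psi_{i-1}(F,S)=\Psi_i(F,S)+\eta|S^+|$. Each $o\in S^+$ was
needy at time $i-1$, and a member of $N(o)$ with the largest value of
$p_{i-1}$ lies in $F$. As $p_{i-1}\ge0$, adding $o$ to $S$ and $N(o)$ to
$F$ changes $\Psi_{i-1}$ by at most
$g_{i-1}(o)+d_{i-1}(o)-u(o)<-\eta$. It follows that
\[
 \Psi_{i-1}\bigl(F\cup N(S^+),\,S\cup S^+\bigr)\le\Psi_i(F,S).
\]
Each set in either packing meets at most $K$ sets in the other, so
$|F\cup N(S^+)|\le K^2|F|$. Start from $(\{e\},\emptyset)$ at time $s$
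and repeat this step down to time zero. We reach a pair $(F,S)$ with
$1\le|F|\le K^{2r}$ in which every member of $S$ meets a member of $F$.
Hence $|S|\le t$, and the hypothesis gives
\[
 p_s(e)\ge\Psi_0(F,S)=u(F)+\eta|F|-u(S)\ge0.
\]
This proves the claim.

Since $u(o)\le1$, each $o$ is needy at most $1/\eta$ times before time
$r$. There is therefore a time $s<r$ at which at most
$|O|/(\eta r)\le\eta|O|$ sets are needy. Fix this time, write $p=p_s$,
and let $d(e,o)$ be the total that $o$ has taken from $e$. Define
\[
 a(e,o)=\frac{d(e,o)+p(e)\,y(e\cap o)}{1+p(e)},\qquad
 a(o)=\sum_{e\in M}a(e,o)\ge0.
\]
We have $\sum_o d(e,o)=u(e)+\eta-p(e)$ and
$\sum_o y(e\cap o)\le1+u(e)$. Thus $\sum_o a(e,o)\le u(e)+\eta$, and
\begin{equation}\label{eq:budget}
 \sum_{o\in O}a(o)\le u(M)+\eta|M|.
\end{equation}
A needy set has $u(o)-a(o)\le1$. By \eqref{eq:budget}, it suffices to
show that $u(o)-a(o)\le1/5+\eta$ for every other $o$.

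Fix such a set $o$ and write $u=u(o)$. We may assume that $u>0$. For
$v\in o$ put $p_v=p(e)$ if $v\in e\in M$, and $p_v=0$ if $M$ does not
cover $v$. Let $q=\max_{v\in o}p_v$ and $d=d_s(o)+\eta$. Since $o$ is not
needy,
\begin{equation}\label{eq:content}
 \sum_{v\in o}p_v\ge u+q-d.
\end{equation}
Moreover $u-a(o)\le\Delta+\eta$, where
\[
 \Delta=u-\frac{d+\sum_{v\in o}p_v\,y(v)}{1+q}.
\]
We show that $\Delta\le1/5$. By \eqref{eq:gain} and \eqref{eq:content},
\[
 (1+q)\Delta\le u+uq-d-u(u+q-d)\le u(1-u).
\]
This is enough if $q\ge1/4$ or $u\le1/4$, so suppose that $q<1/4<u$.

Put $m=|o|-1$. The $m+1$ numbers $y(v)$ with $v\in o$ are at least $u$
and have sum $1+u$. Hence $mu\le1$, and each of them is at most
$1-(m-1)u$. In particular $m\le3$, while $u>0$ gives $m\ge1$. Let
$\sigma=mq-u+d$. By \eqref{eq:content} we have
$0\le\sum_v(q-p_v)\le\sigma$, and so
\[
 \sum_{v\in o}p_v\,y(v)\ge q(1+u)-\sigma\bigl(1-(m-1)u\bigr).
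\]
Substituting this in the definition of $\Delta$ gives
\[
 (1+q)\Delta\le(m-1)(q-u\sigma).
\]
If $m\le2$, then $\Delta\le q/(1+q)<1/5$. If $m=3$ and $q\le1/9$, then
$\Delta\le2q/(1+q)\le1/5$. In the remaining case $m=3$,
$1/9<q<1/4$ and $1/4<u\le1/3$. Using $\sigma\ge3q-u$, we obtain
\[
 (1+q)(5\Delta-1)\le10u^2-1+q(9-30u).
\]
The right side is affine in $q$. It equals $10u(u-\frac13)\le0$ at
$q=1/9$ and $10(u-\frac14)(u-\frac12)\le0$ at $q=1/4$. Thus
$\Delta\le1/5$ here too.
\end{proof}

\section{Routing and coloring the requests}\label{sec:coloring}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cA$ be the set of requests, let $n=|\cA|$, and put
$K=\max\{7,\lceil16/\varepsilon\rceil\}$. All implicit constants depend
only on $\varepsilon$. We shall find a solution with at most
\begin{equation}\label{eq:goal}
 (6/5+8/K)k+O(1)
\end{equation}
colors. This proves the theorem when $k$ exceeds a suitable constant
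$k_0$. Instances with $k\le k_0$ can be solved exactly, as follows. Fix
an edge of $C$, and try every set of at most $k_0$ requests as the set
routed through that edge. This choice determines all the routes. If they
are allowed, apply the algorithm of~\cite{GJMP} with at most $k_0$
colors.

\smallskip\noindent\emph{Cutting the cycle.}
For a nonempty set $X$ of edges, the components of $C-X$ are the
\emph{cells} of $X$. We use the following refinement. Suppose that at
most $W$ tokens are placed on the vertices, and let $w>0$. By adding at
most $2W/w$ edges to $X$, we can ensure that every cell with an edge
holds at most $w$ tokens. Indeed, walk once around $C$ from an edge of
$X$, counting tokens. Whenever the count exceeds $w$, add both edges at
the current vertex and reset the count to zero.

Fix an optimal solution. Let $P_0$ consist of one edge. Given $P_i$, put
a token on each end of each optimal route that meets $P_i$. There are at
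most $2k|P_i|$ tokens. Refine $P_i$ with $w=k/K^2$ to obtain $P_{i+1}$.
Then $P=P_K$ has at most $(4K^2+1)^K$ edges. Call a color class
\emph{rigid} if its routes cover $P$ and at most $K$ of them meet $P$.
Let $\cE$ be the family of routes that lie in rigid classes and avoid
$P$. We claim that
\begin{equation}\label{eq:exceptional}
 \cE\text{ has load at most }k/K\text{ on every edge.}
\end{equation}

In a rigid class, the number of routes meeting $P_i$ is nondecreasing in
$i$. It equals one for $i=0$ and is at most $K$ for $i=K$. Hence it takes
the same value at $i$ and $i+1$ for some $i<K$, and we assign the class
to one such $i$. Its routes that meet $P_i$ then cover $P_{i+1}$. Suppose
that a route of the class belongs to $\cE$ and contains an edge $z$. Let
$B$ be the cell of $P_{i+1}$ containing $z$, and take an edge of
$P_{i+1}$ incident with $B$. The route of the class through that edge
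meets $P_i$ and avoids $z$, so it has an end in $B$. At most $k/K^2$ of
the classes assigned to $i$ can therefore contribute to the load on $z$.
Summing over $i$ proves \eqref{eq:exceptional}.

Call a request \emph{long} if its ends lie in different cells of $P$, and
\emph{short} otherwise. Both paths joining the ends of a long request
meet $P$. For a short request, one of the two paths avoids $P$ and the
other contains all of $P$. The set $V$ of long requests satisfies
$|V|\le|P|k$. The algorithm tries every $k\le n$ and every nonempty $P$
of the stated size for which this inequality holds. The steps below
produce a solution in polynomial time for each choice, and we output the
best one. In bounding the number of colors, we assume that $k$ and $P$
are the ones above.

\smallskip\noindent\emph{Pricing the requests.}
Put a token on each end of each long request, and refine $P$ with
$w=k/(K|P|)$. The resulting set $Q\supseteq P$ has size $O(1)$. The
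\emph{core} of a route of a long request is its shortest subpath that
contains all its edges in $Q$. The \emph{type} of the request is the set
of cores of its allowed routes. The set $T$ of types has size at most
$|Q|^4=O(1)$.

An \emph{item} is a type or a short request. The \emph{paths} of a type
are its members, and the paths of a short request are its allowed routes.
Given $b\in\mathbb Z_{\ge0}^T$, put $b_i=1$ for each short request $i$.
Consider nonnegative variables $x_i$ for the items, $\lambda_f$ for
$f\in P$, and $x_{i,\rho,f}$ whenever $\rho$ is a path of $i$ and
$f\in P\setminus\rho$. Let $R(b)$ be the minimum of
$\sum_ix_i+\sum_f\lambda_f$ subject to
\[
 x_i+\sum_{\rho,f}x_{i,\rho,f}=b_i\quad\text{for every item }i,\qquad
 \sum_{i,\;\rho\ni z}x_{i,\rho,f}\le\lambda_f\quad(f\in P,\ z\in E(C)).
\]
Here $x_i$ counts requests that get a color to themselves, and
$\lambda_f$ counts colors that leave $f$ unused.

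By duality, $R(b)$ is the maximum of $\sum_ib_iy_i$ over all vectors $y$
for which there are nonnegative weights $\mu_f$ on $E(C)$, each of total
at most one, such that
\[
 y_i\le1,\qquad y_i\le\mu_f(\rho)\quad
 (\rho\text{ a path of }i,\ f\in P\setminus\rho).
\]
Replacing $y$ by its positive part keeps it feasible, so we may also
require $y\ge0$. Call such a vector a \emph{price vector}, and give each
long request the price of its type. Price vectors form a convex set. If
the requests in $X\subseteq\cA$ have allowed routes that avoid a common
edge $f\in P$ and have load at most $\ell$ everywhere, then summing
$\mu_f$ over these routes gives
\begin{equation}\label{eq:price}
 y(X)\le\ell.
\end{equation}

A \emph{bundle} is a nonempty set of at most $K$ long requests that have
pairwise edge-disjoint allowed routes. Removing any request from a bundle
frees an edge of $P$. By \eqref{eq:price}, every bundle is admissible, in
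the sense of Section~\ref{sec:exchange}, for every price vector. For a
packing $M$ of bundles, let $b(M)\in\mathbb Z_{\ge0}^T$ count, type by
type, the long requests that $M$ does not cover.

\smallskip\noindent\emph{Completing a packing.}
We show that any packing $M$ of bundles can be extended, in polynomial
time, to a solution with at most
\begin{equation}\label{eq:complete}
 |M|+(1+1/K)R+k/K+O(1)
\end{equation}
colors, where $R=R(b(M))$. Give each bundle one color, and take an
optimal solution of the program for $b(M)$. Each remaining request will
either get a color to itself, or be \emph{sent} to some $f\in P$ with a
route that avoids $f$. The routes sent to $f$ form an interval family, so
they can be colored greedily with as many colors as their largest load.

For each type $i$ and each pair $(\rho,f)$, send
$\lfloor x_{i,\rho,f}\rfloor$ uncovered requests of type $i$ to $f$,
using their routes with core $\rho$. These routes avoid $f$ because
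$P\subseteq Q$. At most $x_i+2|P|$ requests of type $i$ are left, and
they get colors to themselves. If an edge $z$ lies in a route but not in
its core, then $z$ lies in a cell of $Q$ that contains an end of the
route. Replacing cores by routes thus raises each load by at most
$k/(K|P|)$.

Only the route of a short request that avoids $P$ appears in the program,
so we write $x_{i,f}$ for its variables. The incidence matrix of these
routes is an interval matrix and is totally
unimodular~\cite[Chapter~19]{Schrijver}. Put $D=K|P|$. Linear programming
gives the following two roundings.
\begin{enumerate}
\item If such routes have weights $s_i\in[0,1]$ with weighted load
$\ell(z)$, then we can select at least $\sum_is_i$ of them with load at
most $\lceil\ell(z)\rceil$ on every edge $z$.
\item A family of such routes with load $\ell(z)$ can be split into $D$
parts, each with load at most $\lceil\ell(z)/D\rceil$ on every edge $z$.
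\end{enumerate}
For the second, round the constant vector $1/D$ to obtain one part whose
load lies between $\lfloor\ell(z)/D\rfloor$ and $\lceil\ell(z)/D\rceil$,
and use induction on $D$.

Short requests with $x_i=1$ get colors to themselves. For each of the
others put $s_i=1-x_i$, and round the vector $(Dx_{i,f}/s_i)_{f\in P}$ to
a vector $(w_f)$ of nonnegative integers with sum $D$, increasing no
entry by more than one. Group together the requests with the same vector.
There are at most $(D+1)^{|P|}=O(1)$ groups. Apply the first rounding to
each group, and give the unselected requests colors to themselves. In
total, at most $\sum x_i$ short requests have received such colors. Split
the selected requests of a group into $D$ parts by the second rounding,
and send $w_f$ of the parts to $f$. If the group has weighted load
$\ell(z)$, it contributes at most $w_f(\ell(z)/D+1)$ to the load on $z$
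of the routes sent to $f$. All the groups together contribute at most
\[
 \sum_i\bigl(x_{i,f}+s_i/D\bigr)+O(1)\le\sum_ix_{i,f}+R/D+O(1).
\]
The sums here are over the short requests whose route avoiding $P$
contains $z$, and we used $\sum_is_i\le\sum_f\lambda_f\le R$.

The routes sent to $f$ consequently have load at most
$\lambda_f+k/(K|P|)+R/D+O(1)$. Summing over $f$ and adding the other
colors proves \eqref{eq:complete}.

\smallskip\noindent\emph{Choosing the packing.}
Put $\eta=1/(K|P|)$, take $t$ from Lemma~\ref{lem:exchange}, and let
$\gamma=\lceil8K^2t^2/\eta\rceil$. With $Z=\{0,\dots,\gamma-1\}^T$,
define
\[
 \overline R(b)=\frac1{|Z|}\sum_{\zeta\in Z}R(b+\zeta),\qquad
 \Phi(M)=|M|+\overline R(b(M)).
\]
Evaluating $\Phi$ requires $O(1)$ linear programs. Begin with
$M=\emptyset$. As long as removing at most $t$ bundles and adding at most
$t$ bundles gives a packing with $\Phi$ smaller by at least $\eta/2$,
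make that exchange. There are polynomially many exchanges to examine.
Since $\Phi\ge0$ and $\Phi(\emptyset)\le n+\gamma|T|$, the search stops
after $O(n)$ steps. Let $M$ be the final packing and write $b=b(M)$.

For each $c\in\mathbb Z_{\ge0}^T$ fix a price vector $y^c$ that attains
$R(c)$. Let $y$ be the average of $y^{b+\zeta}$ over $\zeta\in Z$. This
is a price vector, and from now on the gain $u$ is taken with respect to
it. Let $X$ be the set of requests, long or short, not covered by $M$.
Prices lie in $[0,1]$, so
$R(b)\le R(b+\zeta)\le y^{b+\zeta}(X)+\gamma|T|$. Averaging over $\zeta$
gives
\begin{equation}\label{eq:value}
 |M|+R(b)\le|M|+y(X)+\gamma|T|=y(\cA)-u(M)+\gamma|T|.
\end{equation}

Consider an exchange that removes $F$ and adds $S$, with $|F|,|S|\le t$,
and results in a packing $M'$. Then $h=b(M')-b$ satisfies
$\|h\|_1\le2Kt$. Write $\langle y,h\rangle=\sum_{i\in T}y_ih_i$. Since
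$y^{b+h+\zeta}$ is also feasible in the dual program for $b+\zeta$,
\[
 R(b+h+\zeta)-R(b+\zeta)\le\langle y^{b+h+\zeta},h\rangle.
\]
At most a fraction $\|h\|_1/\gamma$ of the box $b+h+Z$ lies outside the
box $b+Z$, and all the numbers $\langle y^c,h\rangle$ lie in an interval
of length $\|h\|_1$. It follows that
\[
 \overline R(b+h)-\overline R(b)\le\langle y,h\rangle+\|h\|_1^2/\gamma
 \le\langle y,h\rangle+\eta/2.
\]
As $\langle y,h\rangle=u(F)+|F|-u(S)-|S|$, this says that
$\Phi(M')-\Phi(M)\le u(F)-u(S)+\eta/2$. The search has stopped, so the
left side exceeds $-\eta/2$, and $u(S)\le u(F)+\eta$. Thus
Lemma~\ref{lem:exchange} applies to $M$ and any packing of bundles.

\smallskip\noindent\emph{Comparison with the optimum.}
We bound the price of each class of the optimal solution. A class that
misses an edge of $P$ has price at most one by \eqref{eq:price}. Suppose
next that a class has $j>K$ routes meeting $P$. Deleting any one of them
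leaves a set of price at most one. Each request of the class lies in at
least $j-1$ of these $j$ sets, so the class has price at most
$j/(j-1)\le1+1/K$.

The remaining classes are rigid. Remove from them the requests whose
routes lie in $\cE$. By \eqref{eq:exceptional} and \eqref{eq:price},
these requests have total price at most $k/K$. What is left of a rigid
class is either one short request, routed through all of $P$ and of price
at most one, or a bundle $o$, of price $1+u(o)$. Let $O$ be the packing
formed by these bundles. Then
\[
 y(\cA)\le(1+2/K)k+u(O).
\]
We have $|O|\le k$ and $|M|\le|V|\le|P|k$, so Lemma~\ref{lem:exchange}
gives $u(O)-u(M)\le k/5+3k/K$. Together with \eqref{eq:value}, this
yields
\[
 |M|+R(b)\le(6/5+5/K)k+O(1).
\]
By \eqref{eq:complete}, the number of colors used is at most
$(1+1/K)(6/5+5/K)k+k/K+O(1)$. Since $K\ge7$, this is at most the bound in
\eqref{eq:goal}, and the proof is complete.
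\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} E.~M. Arkin and R.~Hassin, On local search for weighted
$k$-set packing, \emph{Math. Oper. Res.} 23 (1998), 640--648.

\bibitem{Cheng} C.~T. Cheng, Improved approximation algorithms for the
demand routing and slotting problem with unit demands on rings,
\emph{SIAM J. Discrete Math.} 17 (2004), 384--402.

\bibitem{DF} R.~Duh and M.~F\"urer, Approximation of $k$-set cover by
semi-local optimization, in \emph{Proc. 29th ACM Symposium on Theory of
Computing}, 1997, 256--264.

\bibitem{FL} W.~Fernandez de la Vega and G.~S. Lueker, Bin packing can be
solved within $1+\varepsilon$ in linear time, \emph{Combinatorica} 1
(1981), 349--355.

\bibitem{GJMP} M.~R. Garey, D.~S. Johnson, G.~L. Miller, and
C.~H. Papadimitriou, The complexity of coloring circular arcs and chords,
\emph{SIAM J. Algebraic Discrete Methods} 1 (1980), 216--227.

\bibitem{HS} C.~A.~J. Hurkens and A.~Schrijver, On the size of systems of
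sets every $t$ of which have an SDR, with an application to the
worst-case ratio of heuristics for packing problems, \emph{SIAM J.
Discrete Math.} 2 (1989), 68--72.

\bibitem{Kar} I.~A. Karapetian, On the coloring of circular arc graphs
(in Russian), \emph{Dokl. Akad. Nauk Armyan. SSR} 70 (1980), 306--311.

\bibitem{Kumar98} V.~Kumar, Approximating circular arc colouring and
bandwidth allocation in all-optical ring networks, in \emph{Proc. APPROX
1998}, Lecture Notes in Computer Science 1444, Springer, 147--158.

\bibitem{Kumar01} V.~Kumar, An approximation algorithm for circular arc
colouring, \emph{Algorithmica} 30 (2001), 406--417.

\bibitem{McC} R.~M. McConnell, Linear-time recognition of circular-arc
graphs, \emph{Algorithmica} 37 (2003), 93--147.

\bibitem{NK} T.~Niessen and J.~Kind, The round-up property of the
fractional chromatic number for proper circular arc graphs, \emph{J.
Graph Theory} 33 (2000), 256--267.

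\bibitem{RU} P.~Raghavan and E.~Upfal, Efficient routing in all-optical
networks, in \emph{Proc. 26th ACM Symposium on Theory of Computing},
1994, 134--143.

\bibitem{Schrijver} A.~Schrijver, \emph{Theory of Linear and Integer
Programming}, Wiley, 1986.

\bibitem{Tucker} A.~Tucker, Coloring a family of circular arcs,
\emph{SIAM J. Appl. Math.} 29 (1975), 493--502.

\bibitem{VP} M.~Valencia-Pabon, Revisiting Tucker's algorithm to color
circular arc graphs, \emph{SIAM J. Comput.} 32 (2003), 1067--1072.
\end{thebibliography}
\end{document}
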